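\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,stmaryrd,enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\dif}{\mathbf{d}}
\renewcommand{\d}{\mathrm{d}}
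\newcommand{\eps}{\varepsilon}

\title{Topological singular set of Sobolev maps into arbitrary closed manifolds, with applications to weak density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\NN$ be any closed Riemannian manifold, $2\le p<d$ and $n=\lfloor p\rfloor$. We prove that the topological singularities of a map $u\in W^{1,p}(B^d,\NN)$ form a flat chain with coefficients in $\pi_n(\NN)$, endowed with the discrete norm. This chain vanishes exactly when $u$ is a strong limit of smooth maps, and it bounds a chain of size at most $C\int|\nabla u|^n$. This removes the connectivity hypothesis from results of Pakzad--Rivi\`ere and Canevari--Orlandi. If $\pi_1(\NN)$ is finite, the discrete norm can be replaced by the power $\alpha$ of a word norm for every $\alpha<n/(2n-2)$, and this threshold is optimal. If the Hurewicz homomorphism has finite kernel, the word norm itself can be used, and smooth maps are sequentially weakly dense in $W^{1,n}(B^d,\NN)$. Together with known counterexamples, this settles the weak density problem on balls for all spheres.
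\end{abstract}

\section{Introduction}

Let $\NN$ be a closed, connected Riemannian manifold and let $2\le p<d$. Throughout the paper,
\[
 n:=\lfloor p\rfloor,\qquad m:=d-n,\qquad \Omega:=(0,1)^d .
\]
A map in $W^{1,p}(\Omega,\NN)$ may have singularities of dimension $m-1$, with charges in $\pi_n(\NN)$. Extending work of Pakzad and Rivi\`ere \cite{PR}, Canevari and Orlandi \cite{CO1} represented these singularities by a flat chain, under the hypothesis
\begin{equation}\label{H}\tag{H}
 \pi_1(\NN)=\dots=\pi_{n-1}(\NN)=0 .
\end{equation}
Their main result, \cite[Theorem~3.1]{CO1}, bounds the mass of a filling of this chain by the energy and gives a continuity estimate. It is phrased for vector-valued maps, composed with a singular retraction onto $\NN$, and the vector-valued and $\NN$-valued operators determine each other \cite[Section~3.4]{CO1}. The retraction exists only under \eqref{H}, so it is the $\NN$-valued operator that one can hope to generalise. The Hopf singularities of maps in $W^{1,3}(B^4,\SS^2)$ are named in \cite{CO1} as a case beyond the reach of the method.

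The purpose of this paper is to remove \eqref{H}. Our main result, Theorem~\ref{th:main}, constructs the singular chain for every $\NN$, with the same filling and continuity estimates. The topology of $\NN$ only affects the choice of the norm on $\pi_n(\NN)$. The discrete norm, equal to $1$ on all non-zero elements, always works. The word norm used in \cite{CO1} works whenever the Hurewicz homomorphism has finite kernel. If $\pi_1(\NN)$ is finite, all powers of the word norm below an explicit, sharp threshold work.

The rest of the introduction reviews earlier work, outlines the argument and states the applications. Section~\ref{sect:prelim} collects preliminary facts. Theorem~\ref{th:main} is stated and proved in Section~\ref{sect:main}. Section~\ref{sect:weak} deals with weak density and with the optimality of the threshold.

\subsection{Background and motivation}

For $\NN=\SS^n$ and $d=n+1$, the energy controls the length of a minimal connection of the singularities \cite{BCL}. Estimates of this kind imply sequential weak density of smooth maps in $W^{1,n}(\Omega,\NN)$. Weak density is known when $\pi_n(\NN)=0$ \cite{Be91}, under \eqref{H} \cite{Ha}, and for some further targets when $n=2$ \cite{PR}. It fails in general. Bethuel \cite{Be20} disproved it for $W^{1,3}(B^4,\SS^2)$, using branched transport with the critical exponent $3/4$. Detaille and Van Schaftingen \cite{DVS} disproved it for $\NN=\SS^{2k}$, $n=4k-1$, and for a suitable target for each $n\ge2$. To our knowledge, the case of a general target with finite $\pi_n(\NN)$ has remained open, and so has the model case $W^{1,4}(B^5,\SS^3)$. Hardt and Rivi\`ere \cite{HR15} proved weak density in the smaller space $W^{2,2}(B^5,\SS^3)$.

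Without \eqref{H}, singularities have so far been described by objects weaker than flat chains. Hardt and Rivi\`ere \cite{HR03,HR08} introduced scans to treat rational homotopy invariants. The closest result to ours is the recent paper \cite{CO2} by Canevari and Orlandi. It treats integer $p$, Lipschitz domains of dimension $d=p+1$, and targets for which $\pi_1(\NN)$ acts trivially on $\pi_p(\NN)$. It characterises the strong and weak closures of smooth maps by means of ``intersection chains'', which form a larger space than flat chains. Higher dimensions and non-trivial actions are left open there. A criterion for strong approximability in terms of generic spheres, valid for all targets, is due to Bousquet, Ponce and Van Schaftingen \cite{BPVS2}, and we will use it.

\subsection{Sketch of the construction}

The homotopy classes of $u$ on the boundaries of the $(n+1)$-cells of a grid define a chain which approximates the singular set. This is the classical deformation onto a grid \cite{Wh}, also used in \cite{CO2}. Passing from one dyadic grid to the next may cost as much as the whole energy, so the sum over all scales diverges.

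We correct each approximation by a boundary. If $u$ oscillates little on the \emph{boundary} of an $n$-cell, then its restriction to that cell defines an element of $\pi_n(\NN)$, however large the energy inside the cell may be. Once these elements are subtracted, the only cubes that contribute are those on whose $(n-1)$-skeleton $u$ oscillates. Such oscillation is detected by the $L^q$-norm of $\nabla u$ for some $q<n$, and this makes the contributions summable over the scales. Related counts of bad cubes occur in estimates for the degree \cite{BBN} and in the extension of traces \cite{BVS,VS}.

This proves the result for the discrete norm. For stronger norms we must also bound the multiplicities on the bad cubes. We do so with differential forms, using a variant of the integral formulae for rational homotopy invariants that go back to Chen, Sullivan and Novikov; see \cite{HR08}, and \cite{Gr} for the resulting polynomial bounds. The point is that only the $(n-1)$-skeleton enters our estimates.

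\subsection{Applications}

The following statements also hold on the ball, which is bi-Lipschitz equivalent to $\Omega$. The first one extends \cite[Theorem~1]{CO1} to all targets, for $p\ge2$.

\begin{itheorem}\label{th:strong}
Let $\NN$ be any closed, connected manifold, and give $\pi_n(\NN)$ the discrete norm. To each $u\in W^{1,p}(\Omega,\NN)$ there corresponds a flat chain $\bS(u)\in\F_{m-1}(\Omega;\pi_n(\NN))$, which is well defined and continuous in $u$ up to the action of $\pi_1(\NN)$ on the coefficients. It vanishes if and only if $u$ is a strong $W^{1,p}$-limit of smooth maps $\overline\Omega\to\NN$. Moreover, it is the relative boundary of a chain carried by a rectifiable set of $\HH^m$-measure at most $C\int_\Omega|\nabla u|^n$.
\end{itheorem}

\begin{itheorem}\label{th:weak}
Let $2\le n<d$. Suppose that the Hurewicz homomorphism $\pi_n\to H_n(\,\cdot\,;\Z)$ of $\NN$, or of some finite covering of $\NN$, has finite kernel. Then every $u\in W^{1,n}(\Omega,\NN)$ is the weak limit of maps $u_k\in C^\infty(\overline\Omega,\NN)$ such that
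\[
 \limsup_{k\to\infty}\int_\Omega|\nabla u_k|^n\le C\int_\Omega|\nabla u|^n .
\]
\end{itheorem}

The hypothesis holds under \eqref{H}, and whenever $\pi_n(\NN)$ is finite. By the Cartan--Serre theorem, it also holds for every compact connected Lie group and every $n\geq 2$. For spheres we obtain a complete answer.

\begin{icorollary}\label{cor:spheres}
Let $2\le n<d$ and $r\ge1$ be integers. Smooth maps are sequentially weakly dense in $W^{1,n}(B^d,\SS^r)$ if and only if it is not the case that $r$ is even and $n=2r-1$.
\end{icorollary}

The ``only if'' part is the content of \cite{Be20,DVS}.

\subsection{Concluding remarks}

Our counting argument needs $p\ge2$. The range $p<2$ is covered by \cite{PR,CO1} when $\pi_1(\NN)$ is abelian. We do not treat domains with non-trivial topology. The threshold in Theorem~\ref{th:main} is optimal in the sense of Proposition~\ref{prop:sharp}, but we do not determine the best norm for each individual target. We also do not know whether the hypothesis of Theorem~\ref{th:weak} is necessary for simply connected targets other than spheres.

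\section{Notation and preliminaries}\label{sect:prelim}

Unless indicated otherwise, constants $C,c>0$ depend only on $d$, $n$, the target and the norm on its homotopy group.

\subsection{Flat chains and cubical grids}

Let $G$ be a normed abelian group with $|g|\ge1$ for $g\ne0$. The group $\F_i(\Omega;G)$ of relative flat chains is the completion of the polyhedral $i$-chains with respect to
\[
 \F_\Omega(A):=\inf\{\M(R)+\M(T)\colon A=\partial R+T\text{ in }\Omega\},
\]
where $\M$ denotes the mass; see \cite{Fl} and \cite[Section~2.1]{CO1}. We use three standard facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Let $A$ be a cycle of finite mass, and let $\phi$ be a Lipschitz map with $|\phi(x)-x|\le s$ on $\spt A$. By the homotopy formula, $\phi_*A-A=\partial R$, where $R$ is supported within distance $s$ of $\spt A$ and $\M(R)\le Cs\,\M(A)$. Here $C$ depends on the Lipschitz constant of $\phi$.

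\item\label{F2} A polyhedral $i$-chain $A$ with $i<d$ and $\partial A=0$ in $\Omega$ equals $\partial R$ in $\Omega$, for some polyhedral $R$ with $\M(R)\le C\,\F_\Omega(A)$. To see this, write $A=\partial R'+T$ and sweep the relative cycle $T$ radially to $\partial\Omega$ from a point $a\in\Omega$. The swept mass is at most $C\int|x-a|^{-i}\,\d\|T\|$, whose mean over $a$ is at most $C\M(T)$.

\item\label{F3} Let $A$ be a polyhedral chain and $P$ an integer polyhedral chain of complementary dimension. In general position they have an intersection index $\I(A,P)\in G$. We fix the signs so that $\I(\partial A,P)=\I(A,\partial P)$. There holds $\int_{\R^d}|\I(A,P+y)|\,\d y\le C\M(A)\M(P)$.
\end{enumerate}

Given $y\in[0,1)^d$ and $j\ge0$, let $\ell_j:=2^{-j}$ and let $K_j$ be the cubical complex with vertices $y+\ell_j\Z^d$. Its $i$-skeleton is $K_j^i$. A \emph{cube} is a $d$-dimensional cell $Q$, and $\ell(Q)$ is its side. Each cell $\sigma$ has a dual cell $\sigma^*$, oriented so that $\I(\sigma^*,\sigma)=1$. A cochain $a$ defines the chain $a^*:=\sum_\sigma a(\sigma)\sigma^*$, and $\partial a^*=(\delta a)^*$. A cochain $a$ on $K_{j+1}$ induces a cochain $a|_j$ on $K_j$, by summing over the subdivision of each cell. This operation commutes with $\delta$.

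For $0<s<\ell_j/2$, let $\phi_{j,s}$ be the map that acts on each coordinate as follows. It fixes the grid values of $K_j$, sends any point at distance at least $s$ from them to the nearest midpoint of the grid, and is affine in between. The map $\phi_j:=\phi_{j,\ell_j/4}$ is $2$-Lipschitz, and one checks coordinate by coordinate that
\begin{equation}\label{coarsen}
 (\phi_j)_*a^*=(a|_j)^*\qquad\text{for every cochain $a$ on }K_{j+1}.
\end{equation}
If $S$ is a polyhedral $(m-1)$-cycle that avoids $K_j^n$, then for small $s$
\begin{equation}\label{deform}
 (\phi_{j,s})_*S=\sum_{\dim P=n+1}\I(S,P)\,P^* .
\end{equation}
Indeed, $\phi_{j,s}$ maps $\spt S$ into the dual $(m-1)$-skeleton, and the straight homotopy to the identity keeps $\spt S$ away from $K_j^n$.

\subsection{The group $\pi_n(\NN)$ and difference classes}

A connected regular covering $\EE\to\NN$, with the lifted metric, is \emph{admissible} if $\pi_1(\EE)$ acts trivially on
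\[
 G:=\pi_n(\EE)\simeq\pi_n(\NN).
\]
The universal covering is always admissible, and $\NN$ itself is admissible under \eqref{H}. Every continuous map $f$ from an oriented $n$-sphere to $\EE$ then has a class $[f]\in G$.

If $G$ is finitely generated, $|\cdot|_{\mathrm w}$ denotes the word norm for a finite generating set, and $I\colon G\to G\otimes\R$ is the natural map. The image of $I$ is a lattice, and $|g|_{\mathrm w}\le C(1+\|I(g)\|)$.

Fix $\eps\in(0,1)$ such that the balls of radius at most $4\eps$ in $\EE$ are strongly convex. Let $\sigma$ be an oriented $n$-cell, and let $f_0,f_1\colon\sigma\to\EE$ be continuous with $\dist(f_0,f_1)\le2\eps$ on $\partial\sigma$. Joining $f_0$ to $f_1$ by shortest geodesics gives a map $\Gamma\colon\partial\sigma\times[0,1]\to\EE$. Together, $f_0$, $\Gamma$ and $f_1$ form a map on the sphere $\partial(\sigma\times[0,1])$, whose class we denote by $\dif(f_0,f_1;\sigma)$. This is the difference cochain of obstruction theory \cite[\S33]{St}. With the orientation inherited from the face carrying $f_0$, it satisfies
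\begin{equation}\label{addition}
 \dif(f_0,f_1;\partial P)=[f_0|_{\partial P}]-[f_1|_{\partial P}],\qquad
 \dif(f_0,f_1;\sigma)=\sum_{\sigma'}\dif(f_0,f_1;\sigma').
\end{equation}
Here $P$ is an $(n+1)$-cell and $\sigma'$ runs over a subdivision of $\sigma$. The maps are assumed continuous on the $n$-cells involved and $2\eps$-close on their boundaries.

If $f(\partial\sigma)$ has diameter at most $\eps/4$, we cap $f|_\sigma$ with a disk inside a convex ball containing $f(\partial\sigma)$, and call the resulting class $\mathbf b(f;\sigma)$. Convex sets are contractible, so this class is well defined, and
\begin{equation}\label{cap}
 \mathbf b(f;\sigma)=\dif(f,z;\sigma)\quad(z\in\EE\text{ constant}),\qquad
 \dif(f_0,f_1;\sigma)=\mathbf b(f_0;\sigma)-\mathbf b(f_1;\sigma),
\end{equation}
whenever all the terms are defined.

\subsection{Manifold-valued Sobolev maps}\label{sect:Sobolev}

As $p\ge2$, each map in $W^{1,p}(\Omega,\NN)$ has a Sobolev lifting to $\EE$, unique up to deck transformations \cite{BC}. Let $W^{1,p}(\Omega,\EE)$ be the set of all these liftings. We say that $u_k\to u$ in this space if the projections converge strongly in $W^{1,p}$ and $\dist(u_k,u)\to0$ in measure. If only the projections converge, then $u_k\to u$ along a subsequence, after composing each $u_k$ with a suitable deck transformation. This follows from the Poincar\'e inequality, the compactness of $\NN$ and Rellich's theorem.

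Let $\RR$ be the class of locally Lipschitz maps $u\colon\overline\Omega\setminus Z\to\EE$, where $Z=Z(u)$ is a compact polyhedron of dimension at most $m-1$ and $|\nabla u|\le C_u/\dist(\cdot,Z)$. The maps of $\RR$ that are smooth outside $Z$ are dense in $W^{1,p}(\Omega,\EE)$. For $\EE=\NN$ this is \cite[Theorem~2]{Be91}; see also \cite{BPVS1}. The general case follows by lifting, since $Z$ has codimension at least $3$.

For $u\in\RR$, triangulate $Z$ and set, as in \cite{PR,CO1},
\begin{equation}\label{def:S}
 \bS(u):=\sum_{\dim\Delta=m-1}[u|_{\text{small sphere linking }\Delta}]\,\llbracket\Delta\rrbracket .
\end{equation}
By the homotopy addition theorem, with suitable orientations,
\begin{equation}\label{index}
 \I(\bS(u),P)=[u|_{\partial P}]
\end{equation}
for every piecewise affine $(n+1)$-disk $P$ in general position. Moreover, $\partial\bS(u)=0$ in $\Omega$, because the classes of $u$ on the faces of an $(n+2)$-cell add up to zero.

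Finally, we recall the following criterion.

\begin{theorem}[{\cite[Chapter~1]{BPVS2}}]\label{th:BPVS}
A map $u\in W^{1,p}(B^d,\NN)$ is a strong limit of smooth maps $\overline B^d\to\NN$ if and only if there is a summable function $w\colon B^d\to[0,\infty]$ with the following property. For every Lipschitz map $\gamma\colon\SS^n\to B^d$ with $\int_{\SS^n}w\circ\gamma<\infty$, the map $u\circ\gamma$ belongs to $\mathrm{VMO}$ and is homotopic to a constant in $\mathrm{VMO}(\SS^n,\NN)$.
\end{theorem}

Both conditions are invariant under bi-Lipschitz changes of variables, so the criterion holds on $\Omega$ as well.

\section{The construction of the topological singular set}\label{sect:main}

\subsection{Statement of the main results}

Let $\EE$ be an admissible covering of $\NN$. We choose a norm on $G$ and a number $\vartheta\in[0,1)$ in one of three ways.

\begin{enumerate}[label=(\Alph*)]
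\item\label{A} $\EE$ is arbitrary, the norm is the discrete one, and $\vartheta=0$.
\item\label{B} $\EE$ is compact and the Hurewicz homomorphism $G\to H_n(\EE;\Z)$ has finite kernel. The norm is $|\cdot|_{\mathrm w}$, and $\vartheta=0$.
\item\label{C} $\EE$ is compact and simply connected, and $\pi_i(\EE)$ is finite for $i<r$, where $2\le r\le n$. The norm is $|\cdot|_{\mathrm w}^\alpha$, where
\[
 0<\alpha<\alpha_*:=\frac{n(r-1)}{r(n-1)},
\]
and $\vartheta=\alpha/\alpha_*$.
\end{enumerate}

In \ref{B} and \ref{C} the group $G$ is finitely generated. Case~\ref{C} with $r=2$ covers every $\NN$ with finite fundamental group, and gives $\alpha_*=n/(2n-2)$. For $u,v\in W^{1,p}(\Omega,\EE)$, define
\[
 D(u,v):=\int_\Omega\min\{\dist(u,v),1\}\,(|\nabla u|+|\nabla v|)^n,\qquad
 E(u,v):=\int_\Omega(|\nabla u|+|\nabla v|)^n .
\]

\begin{theorem}\label{th:main}
In each of the cases \ref{A}, \ref{B}, \ref{C}, there is a unique continuous map $\bS\colon W^{1,p}(\Omega,\EE)\to\F_{m-1}(\Omega;G)$ such that:
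\begin{enumerate}[label=\emph{(P\textsubscript{\arabic*})},ref=(P\textsubscript{\arabic*})]
\item\label{P1} On $\RR$, the map $\bS$ is given by \eqref{def:S}.
\end{enumerate}
It has the following further properties, for all $u,v\in W^{1,p}(\Omega,\EE)$.
\begin{enumerate}[label=\emph{(P\textsubscript{\arabic*})},ref=(P\textsubscript{\arabic*}),resume]
\item\label{P2} $\bS(u)=0$ if and only if the projection of $u$ to $\NN$ is a strong $W^{1,p}$-limit of smooth maps $\overline\Omega\to\NN$.
\item\label{P3} $\bS(u)=\partial R$ in $\Omega$, for a rectifiable $m$-chain $R$ with $\M(R)\le C\int_\Omega|\nabla u|^n$.
\item\label{P4} $\F_\Omega(\bS(u)-\bS(v))\le C\,D(u,v)^{1-\vartheta}E(u,v)^\vartheta$.
\end{enumerate}
\end{theorem}

Under \eqref{H}, case~\ref{B} applies with $\EE=\NN$. Then \ref{P3} and \ref{P4} are the filling and continuity estimates of \cite[Theorem~3.1]{CO1} for $\NN$-valued maps. The exponent in case~\ref{C} cannot be improved.

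\begin{prop}\label{prop:sharp}
Give $G$ the norm $|\cdot|_{\mathrm w}^\alpha$, with $0<\alpha\le1$. The inequality $\F_\Omega(\bS(u))\le C\int_\Omega|\nabla u|^n$ fails on $\RR$ in the following cases.
\begin{enumerate}[label=(\roman*)]
\item $r-1$ divides $n-1$, $\alpha>\alpha_*$, and $\NN$ is a suitable $(r-1)$-connected manifold.
\item $\NN=\SS^r$ with $r$ even, $n=2r-1$, and $\alpha\ge\alpha_*=n/(n+1)$.
\end{enumerate}
\end{prop}

For instance, the Hopf singularities of maps in $W^{1,3}(B^4,\SS^2)$ can be connected with branched transport cost at most $C\int|\nabla u|^3$ exactly when the exponent of the cost is less than $3/4$.

\subsection{The case of maps with polyhedral singularities}\label{sect:grid}

In this subsection and the next, we prove \ref{P4} for $u,v\in\RR$. Extend both maps by repeated reflection in the faces of $\Omega$, and regard them as maps on the torus $\T:=\R^d/4\Z^d$. This multiplies $D:=D(u,v)$ and $E:=E(u,v)$ by a constant. Let $Z\subset\T$ be the union of their singular sets. Then $S:=\bS(u)-\bS(v)$ is a polyhedral cycle in $\T$ supported in $Z$, and it suffices to bound its flat norm $\F(S)$ in $\T$. Set
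\[
 \psi:=\dist(u,v),\qquad H:=|\nabla u|+|\nabla v|,\qquad h:=\min\{\psi,1\}^{1/n}H,
\]
so that $\int_\T h^n=CD$ and $\int_\T H^n=CE$.

We only consider generic $y$. Thus all the grids $K_j$ are in general position with respect to $Z$; in particular, $K_j^n\cap Z=\emptyset$. Moreover, almost every point of every cell is a point of differentiability of $u$ and $v$ and a Lebesgue point of their gradients. By \eqref{index},
\[
 c_j(P):=[u|_{\partial P}]-[v|_{\partial P}]=\I(S,P)
\]
defines an $(n+1)$-cocycle on $K_j$, and $c_{j+1}|_j=c_j$.

\paragraph{Counting cubes.}
Let $q:=n-1/2$. For a Borel function $f\colon\T\to[0,\infty]$ and a cube $Q\in K_j$, define
\[
 L_f(Q):=\Big(\sum_\tau\ell_j^{\,q-\dim\tau}\int_\tau f^q\Big)^{1/q}.
\]
The sum is over the cells $\tau$ of $K_{j+2}$ with $1\le\dim\tau\le n-1$ that lie in the concentric cube $3Q$. Sums over $Q$ with no further indication run over the cubes of all the grids $K_j$, $j\ge0$.

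\begin{lemma}\label{lemma:count}
For every $t>0$,
\[
 \int_{[0,1)^d}\ \sum_{Q\colon L_f(Q)>t}\ell(Q)^m\,\d y\le Ct^{-n}\int_\T f^n .
\]
\end{lemma}

\begin{proof}
Let $f_j:=f\,\mathbf 1_{\{\ell_jf>ct\}}$. If $c$ is small, then $L_{f-f_j}(Q)^q\le t^q/2$ for every $Q\in K_j$. Hence $L_f(Q)>t$ implies $L_{f_j}(Q)^q>t^q/2$. By Fubini's theorem, the mean over $y$ of $\sum_{Q\in K_j}L_{f_j}(Q)^q$ equals $C\ell_j^{q-d}\int_\T f_j^q$. Since $m-d=-n$ and $q<n$, the left-hand side of the lemma is at most
\[
 Ct^{-q}\int_\T f^q\sum_{j\colon\ell_j>ct/f}\ell_j^{\,q-n}\le Ct^{-q}\int_\T f^q\,(f/t)^{n-q}.\qedhere
\]
\end{proof}

\paragraph{Good and bad cubes.}
A set $X\subset\T\setminus Z$ is \emph{close} if $\psi\le\eps$ on $X$. It is \emph{small} if $u(X)$ and $v(X)$ both have diameter at most $\eps/4$. An $n$-cell $\sigma$ of $K_j$ is \emph{tame} if $\partial\sigma$ is close or small. For a tame cell we define
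\[
 \beta_j(\sigma):=\begin{cases}
 \dif(u,v;\sigma)&\text{if $\partial\sigma$ is close,}\\
 \mathbf b(u;\sigma)-\mathbf b(v;\sigma)&\text{if $\partial\sigma$ is small.}
 \end{cases}
\]
By \eqref{cap}, the two definitions agree when both apply. A cube $Q\in K_j$ is \emph{good} if
\[
 \Sigma_Q:=Q\cap K_{j+1}^{n-1}
\]
is close or small, and \emph{bad} otherwise.

\begin{lemma}\label{lemma:good}
If $Q\in K_j$ is good, then all the $n$-cells of $K_j$ and $K_{j+1}$ in $Q$ are tame, and
\[
 c_j(P)=\beta_j(\partial P),\qquad\beta_j(\sigma)=\beta_{j+1}|_j(\sigma)
\]
for all $(n+1)$-faces $P$ and all $n$-faces $\sigma$ of $Q$. If $Q$ is bad, then $L_h(Q)>c$.
\end{lemma}

\begin{proof}
The boundaries of these $n$-cells lie in $\Sigma_Q$, so the cells are tame when $Q$ is good. If $\Sigma_Q$ is close, the two identities are \eqref{addition} for the pair $(u,v)$. If $\Sigma_Q$ is small, choose $z\in u(\Sigma_Q)$ and $z'\in v(\Sigma_Q)$. Then apply \eqref{addition} to the pairs $(u,z)$ and $(v,z')$, and use \eqref{cap}.

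Since $n\ge2$, the set $\Sigma_Q$ is a connected union of boundedly many $(n-1)$-cells. As $q>n-1$, Morrey's inequality gives $\operatorname{osc}_{\Sigma_Q}\varphi\le CL_h(Q)$ for every Lipschitz function $\varphi$ on $\Sigma_Q$ with $|\nabla\varphi|\le Ch$.

Let $Q$ be bad, so that $\psi>\eps$ somewhere on $\Sigma_Q$. If $\psi\le\eps/2$ at some other point of $\Sigma_Q$, take $\varphi=\max\{\psi,\eps/2\}$. Its oscillation is at least $\eps/2$, and $|\nabla\varphi|\le H\mathbf 1_{\{\psi>\eps/2\}}\le Ch$. Otherwise $H\le Ch$ on all of $\Sigma_Q$. As $\Sigma_Q$ is not small, we can then take $\varphi=\dist(u,u(x_0))$ or $\varphi=\dist(v,v(x_0))$, for a suitable $x_0\in\Sigma_Q$.
\end{proof}

Lemmas~\ref{lemma:count} and \ref{lemma:good} give
\begin{equation}\label{bad}
 \int_{[0,1)^d}\sum_{Q\text{ bad}}\ell(Q)^m\,\d y\le CD .
\end{equation}

\paragraph{Summing over the scales.}

\begin{prop}\label{prop:sum}
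Let a number $\mu(Q)$ be given for each bad cube. Suppose that, for every $J$, one can extend $\beta_0,\dots,\beta_J$ to all $n$-cells in such a way that
\begin{equation}\label{mu}
 |c_j(P)-\beta_j(\partial P)|\le\mu(Q)\quad(j\le J),\qquad
 |\beta_j(\sigma)-\beta_{j+1}|_j(\sigma)|\le\mu(Q)\quad(j<J)
\end{equation}
for all faces $P$, $\sigma$ of all bad cubes $Q\in K_j$. Then
\[
 \F(S)\le C\sum_{Q\ \mathrm{bad}}\ell(Q)^m\mu(Q).
\]
\end{prop}

\begin{proof}
Let $s_j$ be the contribution of $K_j$ to the sum. We may assume that $\sum_js_j<\infty$. Fix $J$ and consider the $(m-1)$-cycles
\[
 A_j:=(c_j-\delta\beta_j)^*,\qquad 0\le j\le J .
\]
By Lemma~\ref{lemma:good}, the cochains $c_j-\delta\beta_j$ and $\beta_j-\beta_{j+1}|_j$ vanish on the faces of good cubes. Therefore
\[
 \M(A_j)\le C\ell_j^{-1}s_j,\qquad\M\big((\beta_j-\beta_{j+1}|_j)^*\big)\le Cs_j .
\]
By \eqref{coarsen},
\[
 A_{j+1}-A_j=\big(A_{j+1}-(\phi_j)_*A_{j+1}\big)+\partial(\beta_j-\beta_{j+1}|_j)^* .
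\]
So \ref{F1} gives $\F(A_{j+1}-A_j)\le C(s_j+s_{j+1})$. Since $\F(A_0)\le\M(A_0)\le Cs_0$, we obtain $\F(A_J)\le C\sum_js_j$.

It remains to compare $A_J$ with $S$. In the rest of the proof, $C'$ may depend on $u$ and $v$, but not on $J$. Let $\sigma$ be an $n$-cell of $K_J$ at distance at least $C'\ell_J$ from $Z$. The gradient bound in the definition of $\RR$ shows that the whole of $\sigma$ is small, and hence $\beta_J(\sigma)=0$. Together with \eqref{deform} and \ref{F1}, this implies that
\[
 S-A_J=(S-c_J^*)+\partial\beta_J^*=\partial R,
\]
where $R$ is an $m$-chain of finite mass. Both $R$ and $A_J$ are supported within distance $C'\ell_J$ of $Z$.

Let $\rho$ be a Lipschitz retraction of a neighbourhood of the polyhedron $Z$ onto $Z$, and let $J$ be large. Then $\rho_*R=0$, because $\dim Z<m$. Thus $\rho_*A_J=\rho_*S=S$. Since $|\rho(x)-x|\le C'\dist(x,Z)$, \ref{F1} yields
\[
 \F(S-A_J)\le C'\ell_J\M(A_J)\le C's_J ,
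\]
which tends to $0$ as $J\to\infty$.
\end{proof}

\begin{proof}[Proof of \ref{P4} on $\RR$, case \ref{A}]
Set $\beta_j:=0$ on the cells that are not tame. Then \eqref{mu} holds with $\mu=1$. Apply Proposition~\ref{prop:sum}, average over $y$ and use \eqref{bad}.
\end{proof}

\subsection{Control of the multiplicities}

In cases~\ref{B} and \ref{C}, we define $\beta_j$ on the remaining cells by rounding a real cochain. Fix $J$. We will construct $n$-cochains $t_j$ on $K_j$, for $j\le J$, with values in $G\otimes\R$. We will also find numbers $\nu(Q)$, independent of $J$, such that for every cube $Q\in K_j$:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $\|I(c_j(P))-t_j(\partial P)\|\le\nu(Q)$ for each $(n+1)$-face $P$ of $Q$;
\item\label{T2} $\|t_j(\sigma)-t_{j+1}|_j(\sigma)\|\le\nu(Q)$ for each $n$-face $\sigma$ of $Q$, if $j<J$;
\item\label{T3} $\|I(\beta_i(\sigma))-t_i(\sigma)\|\le\nu(Q)$ for each tame $n$-cell $\sigma\subset Q$ of $K_i$, where $i\in\{j,j+1\}$ and $i\le J$.
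\end{enumerate}
Given these, on each cell that is not tame we choose $\beta_j(\sigma)\in G$ with $\|I(\beta_j(\sigma))-t_j(\sigma)\|\le C$. By the triangle inequality, \eqref{mu} then holds for the word norm with
\begin{equation}\label{munu}
 \mu(Q)=C(1+\nu(Q)).
\end{equation}

\begin{proof}[Proof of \ref{P4} on $\RR$, case \ref{B}]
The map $G\otimes\R\to H_n(\EE;\R)$ is injective. By de Rham's theorem, there is a closed $n$-form $\omega$ on $\EE$, with values in $G\otimes\R$, such that $I([f])=\int_{\SS^n}f^*\omega$. Set
\[
 t_j(\sigma):=\int_\sigma(u^*\omega-v^*\omega).
\]
The left-hand sides of \ref{T1} and \ref{T2} vanish. If $\partial\sigma$ is close, the left-hand side of \ref{T3} is
\[
 \Big\|\int_{\partial\sigma\times[0,1]}\Gamma^*\omega\Big\|\le C\int_{\partial\sigma}\psi H^{n-1}\le C\int_{\partial\sigma}h^{n-1}.
\]
If $\partial\sigma$ is small but not close, then $\psi\ge\eps/2$ on $\partial\sigma$. The same computation, for the pairs $(u,z)$ and $(v,z')$ with suitable constants $z$, $z'$, gives the bound $C\int_{\partial\sigma}H^{n-1}\le C\int_{\partial\sigma}h^{n-1}$. By H\"older's inequality, we can therefore take $\nu(Q)=CL_h(Q)^{n-1}$.

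By Lemma~\ref{lemma:count} and \eqref{bad}, the bad cubes with $L_h(Q)>t$ satisfy $\sum\ell(Q)^m\le CD\min\{1,t^{-n}\}$ on average over $y$. Proposition~\ref{prop:sum} and \eqref{munu} now give
\[
 \F(S)\le CD+CD\int_0^\infty t^{n-2}\min\{1,t^{-n}\}\,\d t\le CD .\qedhere
\]
\end{proof}

Case~\ref{C} requires two preliminary lemmas. A \emph{form on a cubical complex} $Y$ is a family of smooth forms on the closed cells, compatible under pull-back to faces. These forms make up a differential algebra $\mathcal A^*(Y)$, which computes absolute and relative real cohomology (see \cite{GM}). We write $\|\chi\|_s:=\sum_\tau\|\chi\|_{L^s(\tau)}$, where the sum is over the cells of all dimensions.

\begin{lemma}\label{lemma:primitive}
Let $\Sigma$ be a finite complex made of unit cubical cells, with $\dim\Sigma\le n-1$, and let $2\le i\le n-1$. Every exact $i$-form $\chi$ on $\Sigma$ has a primitive $\eta$ with $\|\eta\|_{q/(i-1)}\le C_\Sigma\|\chi\|_{q/i}$.
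\end{lemma}

\begin{proof}
The integrals of $\chi$ over the $i$-cells form a coboundary. After subtracting the differential of a form of controlled size, taken in a fixed finite-dimensional space, we may assume that they all vanish. We set $\eta=0$ on the $(i-1)$-skeleton and extend $\eta$ to cells of increasing dimension.

Let $\tau=[0,1]^e$ with $e\ge i$, and suppose that $\eta$ has been defined on $\partial\tau$. Let $\pi_{a,0}$ and $\pi_{a,1}$ be the projections onto the faces $\{x_a=0\}$ and $\{x_a=1\}$. The operators $B_a:=(1-x_a)\pi_{a,0}^*+x_a\pi_{a,1}^*$ commute with each other. The form
\[
 \eta_0:=\Big(1-\prod_{a=1}^e(1-B_a)\Big)\eta
\]
only involves $\eta|_{\partial\tau}$, and it extends $\eta|_{\partial\tau}$ to $\tau$. The norms of $\eta_0$ in $L^{q/(i-1)}(\tau)$ and of $\d\eta_0$ in $L^{q/i}(\tau)$ are bounded by those of $\eta$ and $\d\eta=\chi$ on the faces.

The form $\chi':=\chi-\d\eta_0$ is closed, pulls back to zero on $\partial\tau$, and has integral zero if $e=i$. It therefore has a smooth primitive $\eta_1$ which pulls back to zero on $\partial\tau$. Extend $\chi'$ and $\eta_1$ to $\R^e/2\Z^e$ so that they are odd under pull-back by each coordinate reflection. The equation $\d\eta_1=\chi'$ still holds weakly. The Hodge primitive $\eta_2:=\d^*\Delta^{-1}\chi'$ is also odd. By the Calder\'on--Zygmund and Sobolev inequalities, which apply because $q>e\geq i$,
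\[
 \|\eta_2\|_{L^{q/(i-1)}}\le C\|\eta_2\|_{W^{1,q/i}}\le C\|\chi'\|_{L^{q/i}} .
\]
Let $\eta_3$ be the mollification of $\eta_2-\eta_1$ by a radial kernel. It is smooth, closed and odd, so it pulls back to zero on $\partial\tau$. If the kernel is concentrated enough, $\eta:=\eta_0+\eta_1+\eta_3$ is an extension with the required bound.
\end{proof}

\paragraph{An integral formula for rational homotopy classes.}
Let $\EE$ be as in case~\ref{C}, and let $\mathfrak m\colon(\Lambda V,\d)\to\mathcal A^*(\EE)$ be its real minimal Sullivan model. We use the following facts from \cite[\S\S12--16]{FHT}.
\begin{itemize}
\item The graded space $V$ has finite type and is concentrated in degrees $\ge r$, and $V^n=\Hom(G,\R)$.
\item For $f\colon\SS^n\to\EE$, the morphism $f^*\mathfrak m$ is homotopic to one that kills the generators of degree $\ne n$ and sends $\mathsf v\in V^n$ to $\mathsf v([f])\,\mathrm{vol}$. Here $\mathrm{vol}$ is an $n$-form of integral $1$.
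\item The path fibration has a model $(\Lambda V\otimes\Lambda\bar V,\d)$ with $\bar V^i\simeq V^{i+1}$ and $\d(\Lambda\bar V)\subset\Lambda^+V\otimes\Lambda\bar V$. Moreover, $\d\bar{\mathsf v}=\mathsf v$ modulo decomposable elements.
\end{itemize}

Let $F:=(\Lambda\bar V)^{\le n-1}$. This is a finite-dimensional graded space, and $F^0=\R$. The subspace $\Lambda V\otimes F$ is invariant under $\d$, which acts on it as $\d\otimes1+\Theta$. Here $\Theta\in\Lambda V\otimes\operatorname{End}(F)$ has total degree $1$ and satisfies $\d\Theta+\Theta^2=0$, with the Koszul sign rule. Applying a morphism $\Lambda V\to\mathcal A^*(Y)$ to $\Theta$, we obtain
\[
 \omega=\omega_r+\dots+\omega_n,\qquad\d\omega+\omega^2=0 .
\]
The term $\omega_a$ is an $a$-form on $Y$ whose values are endomorphisms that lower the degree by $a-1$. When the morphism is $f^*\mathfrak m$, for a piecewise smooth $f\colon Y\to\EE$, we write $\omega^f$. In that case $|\omega^f_a|\le C|\nabla f|^a$.

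Consider sums $U=1+U_1+\dots+U_{n-1}$, where $U_i$ is an $i$-form whose values lower the degree by $i$. They form a group. The expression $\xi(U):=\d U+\omega U$ satisfies
\begin{equation}\label{Bianchi}
 \d\xi(U)=-\omega\,\xi(U).
\end{equation}
We call $U$ a \emph{gauge} for $\omega$ if $\xi(U)$ is a pure $n$-form. With $U_0:=1$, this means that
\begin{equation}\label{gauge}
 \d U_{i-1}=-\sum_{r\le a\le i}\omega_aU_{i-a}\qquad\text{for }2\le i\le n-1 .
\end{equation}
By \eqref{Bianchi}, the right-hand side is closed as soon as the preceding equations hold. Hence gauges exist if $H^i(Y;\R)=0$ for $2\le i\le n-1$. Likewise, a gauge on the boundary of an $n$-cell $\sigma$ extends to $\sigma$, because $H^i(\sigma,\partial\sigma;\R)=0$ for $i<n$.

If $U$ is a gauge, then $\xi(U)$ takes values in $\Hom(F^{n-1},F^0)$. Its product with any endomorphism that lowers the degree is zero. It follows that $\xi(U)$ is closed, and that any two gauges satisfy
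\begin{equation}\label{change}
 \xi(U')-\xi(U)=\d(U^{-1}U')=\d\big((U^{-1}U')_{n-1}\big).
\end{equation}
Restricting to $\bar V^{n-1}\simeq V^n$, we regard $\xi(U)$ as a form with values in $(V^n)^*=G\otimes\R$.

\begin{lemma}\label{lemma:formula}
Let $Y$ be an oriented cubical $n$-sphere, let $f\colon Y\to\EE$ be piecewise smooth, and let $U$ be a gauge for $\omega^f$. Then $\int_Y\xi(U)=I([f])$, for a suitable sign in the identification $\bar V^{n-1}\simeq V^n$.
\end{lemma}

\begin{proof}
By \eqref{change}, the integral does not depend on $U$. A homotopy of morphisms is a morphism into $\mathcal A^*(Y\times[0,1])$. This cylinder carries a gauge, whose form $\xi$ is closed, so the integral depends only on the homotopy class of $f^*\mathfrak m$. For the representative described above, $\omega=\omega_n$ and $U=1$ is a gauge. Then $\xi(1)=\omega_n$ sends $\bar{\mathsf v}$ to $\pm\mathsf v([f])\,\mathrm{vol}$.
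\end{proof}

\begin{proof}[Proof of \ref{P4} on $\RR$, case \ref{C}]
Set $\kappa:=r/(r-1)$, so that $\kappa(n-1)=n/\alpha_*$. We will obtain \ref{T1}--\ref{T3} with
\begin{equation}\label{nuC}
 \nu(Q)=C\lambda^{\kappa(n-1)},\qquad\lambda:=1+L_H(Q).
\end{equation}
The maps $u$, $v$ are Lipschitz near $K_{J+1}^n$. By mollifying at a very small scale and projecting to $\EE$, we may assume that they are smooth there. This does not change $c_j$, nor the values of $\beta_j$ on tame cells. For generic $y$, it changes the finitely many numbers $\lambda$ involved by at most a constant factor.

\emph{Step 1: local gauges.}
Let $Q\in K_j$ with $j\le J$, and rescale so that $\ell_j=2$. The complex $Y_Q:=Q\cap K_{j+1}^n$ is $(n-1)$-connected, and its $(n-1)$-skeleton is $\Sigma_Q$. We claim that, for $f\in\{u,v\}$, there is a gauge $U=U^{f,Q}$ for $\omega^f$ on $Y_Q$ such that
\begin{equation}\label{bounded}
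 \|U_i\|_{q/i}\le C\lambda^{\kappa i}\quad\text{on }\Sigma_Q,\qquad1\le i\le n-1 .
\end{equation}
For $r\le a\le n-1$ we have $\|\omega_a^f\|_{q/a}\le C\lambda^a\le C\lambda^{\kappa(a-1)}$ on $\Sigma_Q$. Suppose that $U_1,\dots,U_{i-2}$ have been constructed. The right-hand side of \eqref{gauge} is closed on $Y_Q$, hence exact. By H\"older's inequality, its norm $\|\cdot\|_{q/i}$ on $\Sigma_Q$ is at most $C\lambda^{\kappa(i-1)}$. Lemma~\ref{lemma:primitive} gives $U_{i-1}$ on $\Sigma_Q$, and we extend it as a primitive over the $n$-cells, where no estimate is needed. Finally we set $U_{n-1}:=0$. This proves the claim.

By H\"older's inequality, bounds of the form \eqref{bounded} are stable under products and inverses. Let $U$, $U'$ be two gauges for the same $\omega$ on an $n$-cell $\sigma$, both satisfying such bounds on $\partial\sigma$. Then \eqref{change} and Stokes' theorem give
\begin{equation}\label{compare}
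 \Big\|\int_\sigma\xi(U')-\int_\sigma\xi(U)\Big\|\le C\int_{\partial\sigma}|(U^{-1}U')_{n-1}|\le C\lambda^{\kappa(n-1)} .
\end{equation}

\emph{Step 2: the cochains.}
For an $n$-cell $\sigma\subset Q$ of $K_j$ or $K_{j+1}$, set
\[
 t^Q(\sigma):=\int_\sigma\xi(U^{u,Q})-\int_\sigma\xi(U^{v,Q}).
\]
This is additive under subdivision, and $t^Q(\partial P)=I(c_j(P))$ by Lemma~\ref{lemma:formula}. For each $n$-cell $\sigma$ of $K_i$, choose a cube $Q_\sigma\in K_i$ that contains it, and set $t_i(\sigma):=t^{Q_\sigma}(\sigma)$.

If $\sigma\subset Q$ and $i\in\{j,j+1\}$, then $\Sigma_{Q_\sigma}$ is a union of cells of $K_{j+2}$ contained in $3Q$. The bounds of Step~1 for $Q_\sigma$ therefore hold with the number $\lambda$ associated with $Q$. By \eqref{compare},
\[
 \|t_i(\sigma)-t^Q(\sigma)\|\le C\lambda^{\kappa(n-1)} .
\]
This proves \ref{T1} and \ref{T2}. It also shows that it suffices to prove \ref{T3} with $t^Q$ in place of $t_i$.

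\emph{Step 3: tame cells.}
Let $(f_0,f_1)$ be the pair $(u,v)$ if $\partial\sigma$ is close. If $\partial\sigma$ is small, let it be either of the pairs $(u,z)$, $(v,z')$ from \eqref{cap}. A constant map has $\omega=0$, and we give it the gauge $1$. We construct a gauge on the sphere $\partial(\sigma\times[0,1])$ that defines $\dif(f_0,f_1;\sigma)$.

On $\sigma\times\{0\}$ we use $U^{f_0,Q}$. On $\partial\sigma\times[0,1]$, write $\omega^\Gamma=\omega'+\d s\wedge\zeta$, where $\omega'$ and $\zeta$ do not contain $\d s$. We solve
\[
 \partial_sU=-\zeta U,\qquad U|_{s=0}=U^{f_0,Q}|_{\partial\sigma} .
\]
Then $\xi(U)$ has no $\d s$-component, and \eqref{Bianchi} gives $\partial_s\xi(U)=-\zeta\,\xi(U)$. At $s=0$ the form $\xi(U)$ vanishes, being an $n$-form on $\partial\sigma$. So it vanishes on all of $\partial\sigma\times[0,1]$.

The component of $\zeta$ of form degree $a\ge1$ is bounded pointwise by $CH^a$. The same is true for the solution operator of the differential equation, which is a finite sum of iterated integrals of $\zeta$. Hence $U|_{s=1}$ satisfies \eqref{bounded} on $\partial\sigma$. Extend it to a gauge $\widehat U$ for $\omega^{f_1}$ on $\sigma$. By Lemma~\ref{lemma:formula},
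\[
 I(\dif(f_0,f_1;\sigma))=\int_\sigma\xi(U^{f_0,Q})-\int_\sigma\xi(\widehat U).
\]
By \eqref{compare}, replacing $\widehat U$ with $U^{f_1,Q}$ produces an error of at most $C\lambda^{\kappa(n-1)}$. This proves \ref{T3}.

\emph{Step 4: conclusion.}
By \eqref{munu} and \eqref{nuC}, the inequalities \eqref{mu} hold for the norm $|\cdot|_{\mathrm w}^\alpha$ with $\mu(Q)=C(1+L_H(Q))^{\vartheta n}$. By Lemma~\ref{lemma:count} and \eqref{bad}, the bad cubes with $L_H(Q)>t$ satisfy $\sum\ell(Q)^m\le C\min\{D,t^{-n}E\}$ on average over $y$. Since $0<\vartheta<1$ and $D\le E$, Proposition~\ref{prop:sum} gives
\[
 \F(S)\le CD+C\int_0^\infty t^{\vartheta n-1}\min\{D,t^{-n}E\}\,\d t\le CD^{1-\vartheta}E^\vartheta .\qedhere
\]
\end{proof}

\subsection{The case of Sobolev maps}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By dominated convergence, $D$ and $E$ are continuous on pairs of maps in $W^{1,p}(\Omega,\EE)$, and $D(u,u)=0$. Since \ref{P4} holds on the dense class $\RR$, the map $\bS$ has a unique continuous extension, which satisfies \ref{P4} as well.

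To prove \ref{P3}, we may assume that $\mathcal E:=\int_\Omega|\nabla u|^n$ is positive. Let $u_0$ be a constant. By \ref{P4}, we can choose $u_k\in\RR$ converging to $u$ with
\[
 \F_\Omega(\bS(u_{k+1})-\bS(u_k))\le C2^{-k}\mathcal E\qquad\text{for all }k\ge0 .
\]
By \ref{F2}, these differences have polyhedral fillings $R_k$ of mass at most $C2^{-k}\mathcal E$. The series $R:=\sum_kR_k$ converges in mass and has the required properties.

It remains to prove \ref{P2}. If the projection of $u$ is a strong limit of smooth maps, then suitable liftings of these maps converge to $u$ along a subsequence. Hence $\bS(u)=0$ by continuity.

Conversely, let $\bS(u)=0$. Choose $u_k\in\RR$, smooth outside $Z(u_k)$, converging to $u$. We denote projections to $\NN\subset\R^N$ by a bar. Passing to a subsequence and using \ref{F2}, we may assume that $\bS(u_k)=\partial R_k$ in $\Omega$, with $R_k$ polyhedral, and that
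\[
 \sum_k\big(\M(R_k)+\|\bar u_k-\bar u\|_{W^{1,p}}^p\big)<\infty .
\]
The polyhedron $T_k:=Z(u_k)\cup\spt R_k$ satisfies $\HH^m(T_k)\le\M(R_k)$. For a small enough $s_k\in(0,1)$, its $s_k$-neighbourhood $N_k$ therefore satisfies $s_k^{-n}|N_k|\le C\M(R_k)+2^{-k}$. It follows that
\[
 w:=\sum_k\big(s_k^{-n}\mathbf 1_{N_k}+|\bar u_k-\bar u|^p+|\nabla\bar u_k-\nabla\bar u|^p\big)
\]
is summable on $\Omega$.

Let $\gamma\colon\SS^n\to\Omega$ be Lipschitz, with $\int_{\SS^n}w\circ\gamma<\infty$. Whenever $\gamma$ meets $T_k$, the $k$-th term contributes to this integral at least a positive constant depending only on $\gamma$. So $\gamma$ avoids $T_k$ for large $k$. For such $k$, approximate $\gamma$ by the boundary of a piecewise affine disk $P\subset\Omega$ in general position. Then \eqref{index} gives
\[
 [u_k\circ\gamma]=\I(\partial R_k,P)=\I(R_k,\partial P)=0 .
\]
By the choice of $w$, the maps $\bar u_k\circ\gamma$ form a Cauchy sequence in $W^{1,p}(\SS^n)$, with limit $\bar u\circ\gamma$. They converge in $\mathrm{VMO}$ as well, so $\bar u\circ\gamma$ is homotopic to a constant in $\mathrm{VMO}$ \cite{BN}. Theorem~\ref{th:BPVS} completes the proof.
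\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:strong}]
Apply case~\ref{A} of Theorem~\ref{th:main} to a lifting of $u$ to the universal covering. Changing the lifting by a deck transformation makes the corresponding element of $\pi_1(\NN)$ act on the coefficients of $\bS(u)$. This is clear on $\RR$, and it passes to the limit. Continuity up to this action follows from the convergence of liftings recalled in Section~\ref{sect:Sobolev}. Finally, for the discrete norm, the mass of a rectifiable chain is the measure of the set that carries it.
\end{proof}

\section{Applications to weak density}\label{sect:weak}

\subsection{Removal of the singularities}

The next lemma is a version on grids of the dipole construction of \cite{BCL,Be91,PR}.

\begin{lemma}\label{lemma:dipole}
Let $\EE$ be an admissible covering of $\NN$. Suppose that a norm on $G$, with $|g|\geq 1$ for $g\neq 0$, has the following properties.
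\begin{enumerate}[label=(\roman*)]
\item For all $g\in G$ and $z\in\EE$, the class $g$ is represented by a Lipschitz map $f\colon B^n\to\EE$ with $f=z$ on $\partial B^n$ and $\int_{B^n}|\nabla f|^n\le C|g|$.
\item $\F_\Omega(\bS(u))\le C\int_\Omega|\nabla u|^n$ for all $u\in\RR$.
\end{enumerate}
Then the conclusion of Theorem~\ref{th:weak} holds.
\end{lemma}

\begin{proof}
By density and a diagonal argument, it suffices to approximate the projection of a map $u\in\RR$. By (ii) and \ref{F2}, $\bS(u)=\partial R$ in $\Omega$, where $R$ is polyhedral and $\M(R)\le C\int_\Omega|\nabla u|^n$.

For large $j$, let $\Omega_j$ be the union of the cubes of $K_j$ contained in $\Omega$. Set $b(\sigma):=\I(R,\sigma)$ for each $n$-cell $\sigma\subset\Omega_j$. By Fubini's theorem and \ref{F3}, we can choose a generic $y$, depending on $j$, such that
\begin{equation}\label{skeleton}
 \ell_j^m\sum_{\sigma\subset\Omega_j}\Big(\int_\sigma|\nabla u|^n+|b(\sigma)|\Big)\le C\int_\Omega|\nabla u|^n .
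\end{equation}
By \eqref{index}, $[u|_{\partial P}]=b(\partial P)$ for every $(n+1)$-cell $P\subset\Omega_j$.

On each $n$-cell with $b(\sigma)\ne0$, we first make $u$ constant on a tiny interior ball. As $u$ is Lipschitz on $\sigma$, this costs arbitrarily little energy. We then insert in that ball a rescaled representative of $-b(\sigma)$, given by (i). The result is a Lipschitz map $f\colon K_j^n\cap\Omega_j\to\EE$ with $[f|_{\partial P}]=0$ for every $P$. By the scale invariance of the $n$-energy, $\ell_j^m\int|\nabla f|^n$ is bounded by a multiple of the left-hand side of \eqref{skeleton}.

Let $Z_j$ be the dual $(m-1)$-skeleton. Let $\Phi\colon\Omega_j\setminus Z_j\to K_j^n$ be the retraction obtained by successive radial projections in the cells of dimension $d,d-1,\dots,n+1$. It satisfies $|\nabla\Phi|\le C\ell_j/\dist(\cdot,Z_j)$. The map $v_j:=f\circ\Phi$ is of class $\RR$ on $\Omega_j$, and $\bS(v_j)=0$. Each radial projection takes place in a cell of dimension greater than $n$, so integration in polar coordinates gives
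\[
 \int_{\Omega_j}|\nabla v_j|^n\le C\ell_j^m\int_{K_j^n\cap\Omega_j}|\nabla f|^n\le C\int_\Omega|\nabla u|^n .
\]

On the cubes that do not meet $\spt R$ we have $v_j=u\circ\Phi$, and $|\Phi(x)-x|\le C\ell_j$. Hence $v_j\to u$ almost everywhere. This remains true after composing $v_j$ with the similarity that maps $\overline\Omega$ onto the cube $\Omega_j$. By \ref{P2} in case~\ref{A}, the projection of each $v_j$ is a strong $W^{1,n}$-limit of smooth maps. A diagonal argument concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weak}]
Let $\NN'$ be a finite covering of $\NN$ whose Hurewicz homomorphism has finite kernel $G_0$. Then $G$ is finitely generated. For $\gamma\in\pi_1(\NN')$ and $g\in G$ we have $\gamma\cdot g-g\in G_0$. The orbits of the generators of $G$ are therefore finite, and the action of $\pi_1(\NN')$ factors through a finite group. Passing to a further finite covering, we obtain a compact admissible covering $\EE$ of $\NN$. Its Hurewicz kernel is contained in $G_0$, so case~\ref{B} applies.

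Hypothesis (ii) of Lemma~\ref{lemma:dipole} is \ref{P4} with $v$ constant. As $\EE$ is compact, each generator of $G$ has a representative with any prescribed boundary value $z$ and with uniformly bounded energy. Juxtaposing $|g|_{\mathrm w}$ rescaled representatives gives hypothesis~(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
By Serre's theorem \cite{Se}, $\pi_n(\SS^r)$ is finite unless $n=r$, or $r$ is even and $n=2r-1$. For $n=r$, the Hurewicz homomorphism is an isomorphism. So Theorem~\ref{th:weak} applies except when $r$ is even and $n=2r-1$. In that case weak density fails for every $d>n$, by \cite{Be20} and \cite[Theorem~1.2]{DVS}.
\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
For $k\ge1$, let $\varphi_k\colon\SS^r\to\SS^r$ be a based map of degree $k^r$ with Lipschitz constant at most $Ck$.

(i) Let $\NN:=(\SS^r\times\SS^{n+2})\#(\SS^r\times\SS^{n+2})$, whose $(n+1)$-skeleton is $\SS^r\vee\SS^r$. Let $b:=(n-1)/(r-1)$. By Hilton's theorem \cite{Hi}, some iterated Whitehead product of length $b$ of the two spheres has infinite order in $\pi_n(\NN)$. Represent it by a Lipschitz map $f\colon\SS^n\to\SS^r\vee\SS^r$, and set $f_k:=(\varphi_k\vee\varphi_k)\circ f$. By multilinearity,
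\[
 [f_k]=k^{rb}[f],\qquad\int_{\SS^n}|\nabla f_k|^n\le Ck^n .
\]
Let $u_k(x):=f_k(x'/|x'|)$, where $x'$ consists of the first $n+1$ coordinates of $x$, measured from the centre of $\Omega$. Then $\int_\Omega|\nabla u_k|^n\le Ck^n$.

Fix a small $(n+1)$-simplex $P\subset\Omega$ that crosses $\{x'=0\}$ transversally. If $\bS(u_k)=\partial R$ in $\Omega$, then $\I(R,\partial P+y)=\pm[f_k]$ for almost every small $y$. So \ref{F2} and \ref{F3} give
\[
 \F_\Omega(\bS(u_k))\ge c\,|[f_k]|_{\mathrm w}^\alpha\ge c\,k^{\alpha rb}=c\,k^{n\alpha/\alpha_*} .
\]
This is not $O(k^n)$ when $\alpha>\alpha_*$.

(ii) It suffices to treat $\alpha=n/(n+1)$. We check hypothesis (i) of Lemma~\ref{lemma:dipole}; for $r=2$, this is Rivi\`ere's upper bound \cite{Ri}. The Whitehead square $g_0:=[\mathrm{id},\mathrm{id}]$ generates a subgroup of finite index in $\pi_n(\SS^r)$. Composing a representative of $g_0$ with $\varphi_k$ gives a representative of $k^{n+1}g_0$ with energy at most $Ck^n$.

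Every positive integer $a$ can be written as $k^{n+1}+a'$, with $0\le a'\le Ca^{n/(n+1)}$. By juxtaposition, $\pm ag_0$ has a representative of energy at most $C(k^n+a')\le Ca^{n/(n+1)}$. The finitely many cosets only affect the constant, and rotations allow any boundary value. Thus hypothesis (i) holds for the norm $|\cdot|_{\mathrm w}^{n/(n+1)}$.

If the inequality of the proposition were true, Lemma~\ref{lemma:dipole} would give weak density of smooth maps in $W^{1,n}(\Omega,\SS^r)$. This contradicts \cite{Be20,DVS}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Be91} F.~Bethuel, The approximation problem for Sobolev maps between two manifolds, \emph{Acta Math.} 167 (1991), 153--206.

\bibitem{Be20} F.~Bethuel, A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces, \emph{Invent. Math.} 219 (2020), 507--651.

\bibitem{BC} F.~Bethuel and D.~Chiron, Some questions related to the lifting problem in Sobolev spaces, \emph{Contemp. Math.} 446 (2007), 125--152.

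\bibitem{BBN} J.~Bourgain, H.~Brezis and H.-M.~Nguyen, A new estimate for the topological degree, \emph{C. R. Math. Acad. Sci. Paris} 340 (2005), 787--791.

\bibitem{BPVS1} P.~Bousquet, A.~C.~Ponce and J.~Van Schaftingen, Strong density for higher order Sobolev spaces into compact manifolds, \emph{J. Eur. Math. Soc.} 17 (2015), 763--817.

\bibitem{BPVS2} P.~Bousquet, A.~C.~Ponce and J.~Van Schaftingen, \emph{Generic topological screening and approximation of Sobolev maps}, arXiv:2501.18149.

\bibitem{BCL} H.~Brezis, J.-M.~Coron and E.~H.~Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} 107 (1986), 649--705.

\bibitem{BN} H.~Brezis and L.~Nirenberg, Degree theory and BMO, I, \emph{Selecta Math.} 1 (1995), 197--263.

\bibitem{BVS} B.~Bulanyi and J.~Van Schaftingen, Singular extension of critical Sobolev mappings under an exponential weak-type estimate, arXiv:2309.12874.

\bibitem{CO1} G.~Canevari and G.~Orlandi, Topological singular set of vector-valued maps, I: Applications to manifold-constrained Sobolev and BV spaces, \emph{Calc. Var. Partial Differential Equations} 58 (2019), no.~72.

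\bibitem{CO2} G.~Canevari and G.~Orlandi, Topological point singularities of manifold-valued maps and approximability by smooth maps, arXiv:2605.28622.

\bibitem{DVS} A.~Detaille and J.~Van Schaftingen, Analytical obstructions to the weak approximation of Sobolev mappings into manifolds, arXiv:2412.12889.

\bibitem{FHT} Y.~F\'elix, S.~Halperin and J.-C.~Thomas, \emph{Rational Homotopy Theory}, Springer, 2001.

\bibitem{Fl} W.~H.~Fleming, Flat chains over a finite coefficient group, \emph{Trans. Amer. Math. Soc.} 121 (1966), 160--186.

\bibitem{GM} P.~Griffiths and J.~Morgan, \emph{Rational Homotopy Theory and Differential Forms}, Birkh\"auser, 1981.

\bibitem{Gr} M.~Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999, Chapter~7.

\bibitem{Ha} P.~Haj\l{}asz, Approximation of Sobolev mappings, \emph{Nonlinear Anal.} 22 (1994), 1579--1591.

\bibitem{HR03} R.~Hardt and T.~Rivi\`ere, Connecting topological Hopf singularities, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 2 (2003), 287--344.

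\bibitem{HR08} R.~Hardt and T.~Rivi\`ere, Connecting rational homotopy type singularities, \emph{Acta Math.} 200 (2008), 15--83.

\bibitem{HR15} R.~Hardt and T.~Rivi\`ere, Sequential weak approximation for maps of finite Hessian energy, arXiv:1305.7315.

\bibitem{Hi} P.~J.~Hilton, On the homotopy groups of the union of spheres, \emph{J. London Math. Soc.} 30 (1955), 154--172.

\bibitem{PR} M.~R.~Pakzad and T.~Rivi\`ere, Weak density of smooth maps for the Dirichlet energy between manifolds, \emph{Geom. Funct. Anal.} 13 (2003), 223--257.

\bibitem{Ri} T.~Rivi\`ere, Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$, \emph{Comm. Anal. Geom.} 6 (1998), 427--483.

\bibitem{Se} J.-P.~Serre, Homologie singuli\`ere des espaces fibr\'es, \emph{Ann. of Math.} 54 (1951), 425--505.

\bibitem{St} N.~Steenrod, \emph{The Topology of Fibre Bundles}, Princeton University Press, 1951.

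\bibitem{VS} J.~Van Schaftingen, The extension of traces for Sobolev mappings between manifolds, arXiv:2403.18738.

\bibitem{Wh} B.~White, The deformation theorem for flat chains, \emph{Acta Math.} 183 (1999), 255--271.

\end{thebibliography}

\end{document}
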